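\documentclass{amsart}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\mx}{\mathsf m}
\newcommand{\jj}{\mathsf j}
\newcommand{\tX}{\mathsf t_X}
\newcommand{\cov}[1]{[\![#1]\!]}
\newcommand{\ud}{\,\mathrm d}

\begin{document}

\title[Sharp Burkholder-Davis-Gundy inequalities]
{Sharp Burkholder-Davis-Gundy inequalities\\ in UMD$^-$ and UMD$^+$ Banach spaces}
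\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a local martingale with values in a Banach space $X$ and with $M_0=0$.
Yaroslavtsev proved that if $X$ is UMD, then $M_t^*=\sup_{s\le t}\|M_s\|$ and the
Gaussian characteristic $\gamma(\cov{M}_t)$ of the covariation form have equivalent
moments. For each of the two inequalities we find the exact hypothesis on $X$ and
the exact order of the constant in $p$.

The upper bound holds if and only if $X$ is UMD$^-$, and then
\[
 \|M_t^*\|_p\le C\bigl(\beta_X^-\|\gamma(\cov{M}_t)\|_p
 +\sqrt p\,\|\sigma(\cov{M}_t)\|_p+p\,\|\Delta M_t^*\|_p\bigr),\qquad 1\le p<\infty,
\]
where $C$ is absolute, $\sigma^2$ is the weak variance, and $\Delta M_t^*$ is the
largest jump. In particular, continuous martingales obey the bound with a constant
of order $\sqrt p$. The lower bound holds if and only if $X$ is UMD$^+$, and its best
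constant has the order of the largest Gaussian sum of $\lceil p\rceil$ unit vectors
of $X$. Both necessity statements need only continuous martingales.

As applications we show that dyadic decoupling, general decoupling and UMD$^-$ are
the same property, and that the decoupling constant of such a Banach space is bounded
in $p$. This answers questions of Cox and Geiss and of Cox and Veraar.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The inequalities of Burkholder, Davis, and Gundy \cite{BDG} measure a real-valued
local martingale $M$ with $M_0=0$ by its quadratic variation:
\[
 \|M_t^*\|_p\eqsim_p\bigl\|[M]_t^{1/2}\bigr\|_p,\qquad 1\le p<\infty,\quad t\ge0.
\]
Here $M_t^*=\sup_{s\le t}|M_s|$ and $\|\cdot\|_p$ is the $L^p$-norm. The growth of
the constants is classical too (see \cite{Bur73,Os}). The constant in the upper bound
for $M^*_t$ is of order $p$, and of order $\sqrt p$ if $M$ is continuous. The constant
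in the lower bound is of order $\sqrt p$.

For Brownian stochastic integrals with values in a UMD Banach space $X$, two-sided
estimates are due to Garling \cite{Gar85}, McConnell \cite{McC}, and van Neerven,
Veraar, and Weis \cite{NVW}. Yaroslavtsev \cite{Y} treated all local martingales
$M:\R_+\times\Omega\to X$ with $M_0=0$. He showed that if $X$ is UMD, then
\begin{equation}\label{eq:Y}
 \|M_t^*\|_p\eqsim_{p,X}\|\gamma(\cov{M}_t)\|_p,\qquad 1\le p<\infty,\quad t\ge0,
\end{equation}
where now $M_t^*=\sup_{s\le t}\|M_s\|$. The \emph{covariation bilinear form}
$\cov{M}_t$ is a random bounded bilinear form on $X^*\times X^*$ such that
$\cov{M}_t(x^*,y^*)=[\langle M,x^*\rangle,\langle M,y^*\rangle]_t$ a.s.\ for all
$x^*,y^*$. The \emph{Gaussian characteristic} $\gamma(V)$ of a form $V$ is the
$L^2$-norm of a centered $X$-valued Gaussian random variable with covariance $V$.
We put $\gamma(\cov{M}_t)=\infty$ when the form or the Gaussian variable does not
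exist.

The UMD property is necessary for \eqref{eq:Y} as a whole, but it is the conjunction
of two weaker properties introduced by Garling \cite{Gar90}. Let $(r_n)$ be an
independent Rademacher sequence, and let $\beta_X^-,\beta_X^+\in[1,\infty]$ be the
least constants such that
\begin{equation}\label{eq:UMDpm}
 \Bigl\|\sum_n d_n\Bigr\|_2\le\beta_X^-\Bigl\|\sum_n r_nd_n\Bigr\|_2,\qquad
 \Bigl\|\sum_n r_nd_n\Bigr\|_2\le\beta_X^+\Bigl\|\sum_n d_n\Bigr\|_2
\end{equation}
for all finite $X$-valued martingale difference sequences. The space $X$ is
\emph{UMD$^\pm$} if $\beta_X^\pm<\infty$. Both constants are at most the UMD constant
$\beta_{2,X}$. The space $L^1$ is UMD$^-$ but not UMD, and van Neerven \cite{vN} has
recently constructed a UMD$^+$ space which is not UMD.

In discrete time the upper bound in \eqref{eq:Y} is equivalent to UMD$^-$. Whether
UMD$^-$ suffices in continuous time was left open in \cite[Subsection 6.3]{Y}. As for
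the constants, the explicit upper estimate in \cite[Section 2]{Y} is of order
$p^{3/2}$. The usual good-$\lambda$ extrapolation gives the order $p$, but no better
order for continuous martingales. The order $\sqrt p$ was obtained by Seidler
\cite{Sei} for stochastic integrals in $2$-smooth spaces (see also Pinelis
\cite{Pin}), with a larger norm of the integrand. The later work \cite{Y2,BY} on
tangent martingales assumes UMD and does not address the optimal constants.

\medskip

This leads to the following question. \emph{In which Banach spaces does each half of
\eqref{eq:Y} hold, and how does its best constant grow with $p$?} To state the answer
we put
\[
 \sigma(V)=\sup_{\|x^*\|\le1}V(x^*,x^*)^{1/2},\qquad
 \Delta M_t^*=\sup_{s\le t}\|\Delta M_s\|,
\]
so that $\Delta M^*_t\le\sigma(\cov{M}_t)\le\gamma(\cov{M}_t)$. With $(\gamma_n)$
independent standard Gaussian variables, we also put
\[
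 \tX(p)=\sup\Bigl\{\Bigl\|\sum_{n=1}^{\lceil p\rceil}\gamma_nx_n\Bigr\|_2:
 \ x_n\in X,\ \|x_n\|\le1\Bigr\}.
\]
Throughout, $C$ and $c$ denote positive absolute constants, which may change from
line to line.

\begin{theorem}\label{thm:main}
Let $X$ be a Banach space, $M:\R_+\times\Omega\to X$ a local martingale with $M_0=0$,
$t\ge0$, and $1\le p<\infty$.
\begin{enumerate}[\rm(i)]
\item If $X$ is UMD$^-$, then
\begin{equation}\label{eq:upper}
 \|M_t^*\|_p\le C\bigl(\beta_X^-\|\gamma(\cov{M}_t)\|_p
 +\sqrt p\,\|\sigma(\cov{M}_t)\|_p+p\,\|\Delta M_t^*\|_p\bigr).
\end{equation}
\item If $X$ is UMD$^+$, then $\cov{M}_t$ exists, $\gamma(\cov{M}_t)<\infty$ a.s., and
\begin{equation}\label{eq:lower}
 \|\gamma(\cov{M}_t)\|_p\le C\beta_X^+\,\tX(p)\,\|M_t^*\|_p.
\end{equation}
\end{enumerate}
\end{theorem}

In \eqref{eq:upper} the geometry of $X$ enters only the first term, and the growth in
$p$ only the other two. The next theorem shows that neither the hypotheses nor the
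orders in $p$ can be improved, for any space $X$. Let $A_p(X)$ and $B_p(X)$ be the
least constants, possibly infinite, such that
\[
 \|M_t^*\|_p\le A_p(X)\|\gamma(\cov{M}_t)\|_p,\qquad
 \|\gamma(\cov{M}_t)\|_p\le B_p(X)\|M_t^*\|_p
\]
for all $M$ and $t$ as above. Define $A_p^c(X)$ and $B^c_p(X)$ in the same way with
continuous $M$ only.

\begin{theorem}\label{thm:sharp}
For every Banach space $X\ne\{0\}$ and every $1\le p<\infty$:
\begin{enumerate}[\rm(i)]
\item $A_p(X)<\infty$ $\Longleftrightarrow$ $A_p^c(X)<\infty$ $\Longleftrightarrow$
$X$ is UMD$^-$;
\item $c(A_1(X)+p)\le A_p(X)\le C(A_1(X)+p)$;
\item $c\sqrt p\le A_p^c(X)\le C(A_1(X)+\sqrt p)$;
\item $c\max\{\beta_X^+,\tX(p)\}\le B_p^c(X)\le B_p(X)\le C\beta_X^+\tX(p)$.
\end{enumerate}
\end{theorem}

One always has $\sqrt p\le\tX(p)\le\lceil p\rceil$, and $\tX(p)\lesssim_X\sqrt p$ if
and only if $X$ has type $2$ (Lemma \ref{lem:blocks}). So in a UMD space the scalar
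orders persist in the upper bound, but not always in the lower bound. For example,
$B_p(\ell^q)\eqsim_qp^{1/q}$ when $1<q\le2$.

\smallskip

We now describe the proof. Section \ref{sec:discrete} deals with discrete time. To
bound the probability of the event $A$ that a martingale is large, we apply the $L^1$
inequality under the measure $\P(\cdot\,|A)$. The change of measure creates a drift,
which is controlled by the weak variance and the relative entropy, with no geometric
assumption. Conditioning on a rare event and paying with entropy is Marton's method
\cite{Mar}; for its combination with Girsanov's theorem see \cite{DGW}. We pass from
tails to moments by a good-$\lambda$ inequality with $p$-dependent parameters, as
Hitczenko did in \cite{Hit}.

The passage to continuous time in \cite{Y} uses finite dimensional quotients of $X$,
which need not inherit UMD$^-$. In Section \ref{sec:prelim} we instead approximate $M$
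by martingales with values in finite dimensional \emph{subspaces}. This is possible in
every Banach space. Theorem \ref{thm:main} is then proved in Section \ref{sec:cont}.

Section \ref{sec:ram} contains the proof of Theorem \ref{thm:sharp}. Its main
ingredient is that the upper bound for dyadic martingales already forces tangent
sequences to have comparable Gaussian characteristics.

\smallskip

Section \ref{sec:appl} is devoted to applications. Besides sub-Gaussian tail bounds
for stochastic integrals, we obtain a result on decoupling. Let $D_p(X)$ be the least
constant such that $\|\sum_nd_n\|_p\le D_p(X)\|\sum_ne_n\|_p$ for every finite adapted
sequence $(d_n)$ in $L^p(\Omega;X)$, where $(e_n)$ is its decoupled tangent sequence
(see Subsection \ref{subsec:tangent}).

\begin{theorem}\label{thm:dec}
For a Banach space $X$ the following are equivalent:
\begin{enumerate}[\rm(a)]
\item $X$ is UMD$^-$;
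\item the first inequality in \eqref{eq:UMDpm} holds, with some constant, for all
Paley-Walsh martingales;
\item $D_p(X)<\infty$ for some $1\le p<\infty$;
\item $\sup_{1\le p<\infty}D_p(X)<\infty$.
\end{enumerate}
Moreover, $D_p(X)\le CD_1(X)\le C^2\beta_{2,X}$ for all $1\le p<\infty$.
\end{theorem}

Hitczenko \cite{Hit} proved (d) for $X=\R$. Cox and Veraar \cite{CV} proved it for
Hilbert spaces, showed that (c) gives $D_p(X)=O(p)$, and asked whether (c) implies (d).
Theorem \ref{thm:dec} answers this for Banach spaces. Whether (b) implies (c) was asked
by Cox and Geiss \cite{CG}, who also showed that (b) characterizes the upper bound for
Brownian stochastic integrals.

\smallskip

Two quantitative points are not settled here. Our proof that (b) implies (a) gives
an exponential dependence between the constants, and we do not know whether this is
needed. Also, parts (iii) and (iv) of Theorem \ref{thm:sharp} identify the constants
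up to a factor depending on $X$, whereas part (ii) does so up to an absolute factor.

\section{Burkholder-Davis-Gundy inequalities: the discrete time case}\label{sec:discrete}

\subsection{Notation and standard tools}

All Banach spaces are real, nonzero and separable. Separability is no restriction,
since martingales are essentially separably valued. For a finite sequence
$x=(x_n)_{n=1}^N$ in $X$ we write $x^{[k]}=(\one_{n\le k}x_n)_n$ and
\begin{align*}
 \mx(x)&=\max_{k}\Bigl\|\sum_{n\le k}x_n\Bigr\|,&
 \gamma(x)&=\Bigl\|\sum_n\gamma_nx_n\Bigr\|_2,\\
 \sigma(x)&=\sup_{\sum c_n^2\le1}\Bigl\|\sum_nc_nx_n\Bigr\|,&
 \jj(x)&=\max_n\|x_n\|.
\end{align*}
For random sequences these quantities are taken pointwise. All four are norms, are at
most $\sum_n\|x_n\|$, and increase along $x^{[1]},x^{[2]},\dots$. We have
$\jj\le\sigma\le\gamma$ and $\jj\le2\mx$. By the contraction principle, $\gamma$ and
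$\sigma$ do not increase when the entries are multiplied by scalars in $[-1,1]$.

We use two facts from \cite[Chapters 6 and 7]{HNVW2}. First,
\begin{equation}\label{eq:RG}
 \Bigl\|\sum_nr_nx_n\Bigr\|_2\le\sqrt{\pi/2}\,\gamma(x).
\end{equation}
Second, by the Maurey-Pisier theorem, if $X$ does not contain the spaces
$\ell^\infty_n$ uniformly, then $X$ has finite cotype and for some $\kappa_X<\infty$
\begin{equation}\label{eq:GR}
 \gamma(x)\le\kappa_X\,\E\Bigl\|\sum_nr_nx_n\Bigr\|.
\end{equation}

Filtrations $(\F_n)_{n=0}^N$ are arbitrary, and $\E_n=\E(\cdot\,|\F_n)$. A
\emph{Paley-Walsh sequence} is a sequence $(r_nv_n)$ in which $v_n$ is a function of
$r_1,\dots,r_{n-1}$.

\begin{remark}\label{rem:PW}
Suppose only that each $r_n$ is independent of $(r_1,\dots,r_{n-1},v_1,\dots,v_n)$. By
the transfer theorem \cite[Theorem 6.10]{Kal}, the joint law can be realized with
$v_n=\psi_n(r_1,\dots,r_{n-1},U_1,\dots,U_n)$, where $(U_n)$ is independent of $(r_n)$.
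Conditionally on $(U_n)$ this is a Paley-Walsh sequence. Hence $L^p$ inequalities for
Paley-Walsh sequences extend to such $(r_nv_n)$ with the same constants (see \cite{CG}
for a general result).

They extend in particular to every \emph{conditionally symmetric} sequence $d$, i.e.\
an adapted sequence for which the law of $d_n$ given $\F_{n-1}$ is symmetric. Indeed,
take $(r_n)$ independent of $\F_N$ and $v_n=r_nd_n$.
\end{remark}

The following is a form of Burkholder's good-$\lambda$ lemma \cite{Bur73}.

\begin{lemma}\label{lem:good}
Let $\Psi\in\{\mx,\gamma\}$, $1\le p<\infty$, and $K>0$. Let $h$ be adapted, and let
$(W_n)$ be predictable and nondecreasing with $\|h_n\|\le KW_n$. Put
$h^{m,s}_n=\one_{n>m}\one_{W_n\le s}h_n$. If
\[
 \P\bigl(\Psi(h^{m,s})>Ks\,\big|\,B\bigr)\le\tfrac12 3^{-p}
\]
for all $m$, all $s>0$, and all $B\in\F_m$ with $\P(B)>0$, then
$\|\Psi(h)\|_p\le6K\|W_N\|_p$.
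\end{lemma}

\begin{proof}
Fix $\lambda>0$, and put $s=\lambda/K$ and $\mu=\inf\{n:\Psi(h^{[n]})>\lambda\}$. On
$\{\mu=m,\ W_N\le s\}$ we have $\Psi(h^{[m]})\le2\lambda$, and so
$\Psi(h)\le2\lambda+\Psi(h^{m,s})$. Take $B=\{\mu=m\}$ and sum over $m$. This gives
\[
 \P(\Psi(h)>3\lambda)\le\tfrac123^{-p}\P(\Psi(h)>\lambda)+\P(KW_N>\lambda).
\]
Integrate against $p\lambda^{p-1}\ud\lambda$. The first term on the right can be
absorbed, because $\Psi(h)\le NKW_N$.
\end{proof}

We also need Davis's decomposition \cite{Dav}. For an adapted sequence $d$ put
\begin{equation}\label{eq:davis}
 y_n=d_n\one_{\|d_n\|\le2\jj(d^{[n-1]})},\qquad h_n=y_n-\E_{n-1}y_n.
\end{equation}
Then $\|h_n\|\le4\jj(d^{[n-1]})$ and
$\|d_n-y_n\|\le2\jj(d^{[n]})-2\jj(d^{[n-1]})$. If $d$ is a martingale difference
sequence, then $d_n-h_n=(d_n-y_n)-\E_{n-1}(d_n-y_n)$. The dual Doob inequality
$\|\sum\E_{n-1}\xi_n\|_p\le p\|\sum\xi_n\|_p$ for $\xi_n\ge0$ therefore gives
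\begin{equation}\label{eq:davis2}
 \sum_n\|d_n-y_n\|\le2\jj(d),\qquad
 \Bigl\|\sum_n\|d_n-h_n\|\Bigr\|_p\le4p\|\jj(d)\|_p.
\end{equation}

\begin{lemma}\label{lem:extra}
Let $\{\Psi,\Psi'\}=\{\mx,\gamma\}$ and $K\ge1$. Suppose that $\P(\Psi(d)>K)\le1/18$
for every martingale difference sequence with $\Psi'(d)\le1$ a.s. Then
\[
 \|\Psi(d)\|_q\le CK\|\Psi'(d)\|_q,\qquad1\le q\le2,
\]
for every martingale difference sequence. The same is true within the class of
Paley-Walsh sequences.
\end{lemma}

\begin{proof}
Take $h$ from \eqref{eq:davis} and $W_n=\Psi'(h^{[n-1]})+4\jj(d^{[n-1]})$. Then
$\Psi'(h^{[n]})\le W_n$, so $\Psi'(h^{m,s})\le2s$. Also, $h^{m,s}$ is a martingale
difference sequence under $\P(\cdot\,|B)$ for $B\in\F_m$. Lemma \ref{lem:good} gives
$\|\Psi(h)\|_q\le12K\|W_N\|_q$. We conclude by \eqref{eq:davis2} and $\jj\le2\Psi'$.

If $d$ is Paley-Walsh, then $\|d_n\|$ is predictable. Hence $h=y$, and $h^{m,s}$ is
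Paley-Walsh on each atom of $\F_m$, so the same proof applies.
\end{proof}

\subsection{The upper bound}

Let $a_X\ge1$ be the least constant such that $\E\,\mx(d)\le a_X\E\gamma(d)$ for all
martingale difference sequences.

\begin{remark}\label{rem:aX}
Suppose that $\|\sum d_n\|_p\le A\|\gamma(d)\|_p$ for some $p\ge1$ and all martingale
difference sequences. By Doob's weak type inequality, Lemma \ref{lem:extra} applies with
$K=18A$. Thus $\|\mx(d)\|_q\le CA\|\gamma(d)\|_q$ for $1\le q\le2$, and $a_X\le CA$. In
particular, $a_X\le C\beta_X^-$ by \eqref{eq:RG}.
\end{remark}

\begin{theorem}\label{thm:discupper}
If $a_X<\infty$, then for every martingale difference sequence $d$ and every
$1\le p<\infty$
\[
 \|\mx(d)\|_p\le400\bigl(a_X\|\gamma(d)\|_p+\sqrt p\,\|\sigma(d)\|_p
 +p\,\|\jj(d)\|_p\bigr).
\]
\end{theorem}

A change of measure destroys the martingale property. So we first show that the
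$L^1$ inequality does not see compensators.

\begin{lemma}\label{lem:comp}
For every integrable adapted sequence $y$,
\[
 \E\,\mx\bigl((y_n-\E_{n-1}y_n)_n\bigr)\le a_X\E\gamma(y).
\]
\end{lemma}

\begin{proof}
Write $\bar y_n=\E_{n-1}y_n$. Fix $k\ge1$. Let $T_1,\dots,T_N$ be independent, uniform
on $\{1,\dots,k\}$, and independent of $\F_N$. Put
\[
 D_{n,i}=\one_{T_n=i}\,y_n-\frac{\one_{T_n\ge i}}{k-i+1}\,\bar y_n,
 \qquad1\le n\le N,\quad1\le i\le k.
\]
Order the pairs $(n,i)$ lexicographically. At step $(n,i)$ reveal whether $T_n=i$,
and if so reveal $\F_n$. Given the earlier steps and $T_n\ge i$, the event $T_n=i$ has
probability $1/(k-i+1)$. So $D$ is a martingale difference sequence.

Since $\P(T_n\ge i)=(k-i+1)/k$, we have
$\E(\sum_iD_{n,i}\,|\,\F_N)=y_n-\bar y_n$ and
$\E\sum_{i\le T_n}(k-i+1)^{-2}\le(1+\log k)/k$. By Jensen's inequality and the triangle
inequality for $\gamma$,
\[
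 \E\,\mx(y-\bar y)\le\E\,\mx(D)\le a_X\E\gamma(D)
 \le a_X\E\gamma(y)+a_X\Bigl(\frac{1+\log k}k\Bigr)^{1/2}\sum_n\E\|\bar y_n\|.
\]
Now let $k\to\infty$.
\end{proof}

Next we fix notation for the change of measure. Let $\P(A)>0$ and $\Q=\P(\cdot\,|A)$.
Put $Z_n=\P(A|\F_n)/\P(A)$ and $\rho_n=Z_n/Z_{n-1}$, with $0/0=1$. Then
$\E_{n-1}\rho_n=1$, and $\E^\Q_{n-1}\xi=\E_{n-1}(\rho_n\xi)$ $\Q$-a.s.\ for bounded
$\F_n$-measurable $\xi$. Let
\[
 \phi(z)=z\log z-z+1,\qquad H_n=\E_{n-1}\phi(\rho_n).
\]
We have $\E^\Q H_n=\E Z_n\log Z_n-\E Z_{n-1}\log Z_{n-1}$. Since $Z_N\le1/\P(A)$ and
$\E Z_0\log Z_0\ge0$, summation gives the chain rule bound
\begin{equation}\label{eq:entropy}
 \E^\Q\sum_nH_n\le\log\frac1{\P(A)}.
\end{equation}

\begin{proposition}\label{prop:bernstein}
Let $y$ be adapted with $\gamma(y)\le\Gamma$, $\sigma(y)\le S$ and $\jj(y)\le J$ a.s.,
where $\Gamma,S,J$ are constants. Let $h_n=y_n-\E_{n-1}y_n$. Then
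\[
 \P\bigl(\mx(h)>2a_X\Gamma+S\sqrt{6u}+12Ju\bigr)\le e^{-u},\qquad u>0.
\]
\end{proposition}

\begin{proof}
The inequality $\log w\ge1-1/w$ with $w=\sqrt z$ gives $\phi(z)\ge(1-\sqrt z)^2$. Put
$c(z)=1-1/\max\{z,\frac12\}$. For $z\le\frac12$ we have $\phi(z)\ge\frac1{12}$ and
$c(z)^2=1$. For $z\ge\frac12$ we have $zc(z)^2=(1-\sqrt z)^2(1+z^{-1/2})^2$. Therefore
\begin{equation}\label{eq:phi}
 (1-2z)_+\le12\phi(z),\qquad zc(z)^2\le6\phi(z),\qquad z\ge0.
\end{equation}

Let $A$ be the event in the statement, and suppose that $\P(A)>e^{-u}$. With the
notation above, put $w_n=y_n/\max\{\rho_n,\frac12\}$. Then $\Q$-a.s.
\[
 \E^\Q_{n-1}w_n=\E_{n-1}\bigl(y_n\min\{1,2\rho_n\}\bigr)
 =\E_{n-1}y_n-\E_{n-1}\bigl(y_n(1-2\rho_n)_+\bigr),
\]
and hence
\[
 h_n=\bigl(w_n-\E_{n-1}^\Q w_n\bigr)+c(\rho_n)y_n
 -\E_{n-1}\bigl(y_n(1-2\rho_n)_+\bigr).
\]
We estimate $\E^\Q\mx(\cdot)$ for the three sequences on the right.

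Since $\gamma(w)\le2\Gamma$, Lemma \ref{lem:comp} under $\Q$ bounds the first by
$2a_X\Gamma$. The second is at most $S\,\E^\Q(\sum_nc(\rho_n)^2)^{1/2}$. By
\eqref{eq:phi}, $\E^\Q_{n-1}c(\rho_n)^2\le6H_n$, so \eqref{eq:entropy} bounds it by
$S\sqrt{6u}$. By \eqref{eq:phi} and \eqref{eq:entropy} again, the third is at most
$12J\,\E^\Q\sum_nH_n\le12Ju$.

Thus $\E^\Q\mx(h)\le2a_X\Gamma+S\sqrt{6u}+12Ju$. This contradicts $\Q(A)=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:discupper}]
Take $y$ and $h$ from \eqref{eq:davis}, and put
\[
 W_n=a_X\gamma(d^{[n-1]})+\sqrt p\,\sigma(d^{[n-1]})+p\,\jj(d^{[n-1]}).
\]
Since $\|y_n\|\le2\jj(d^{[n-1]})$, we have $\gamma(y^{[n]})\le3\gamma(d^{[n-1]})$ and
$\sigma(y^{[n]})\le3\sigma(d^{[n-1]})$. So $y^{m,s}$ satisfies the hypotheses of
Proposition \ref{prop:bernstein} with $\Gamma=3s/a_X$, $S=3s/\sqrt p$ and $J=2s/p$.
Under $\P(\cdot\,|B)$, where $B\in\F_m$, its compensated sequence is $h^{m,s}$. Taking
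$u=2p$ we get
\[
 \P\bigl(\mx(h^{m,s})>65s\,\big|\,B\bigr)\le e^{-2p}\le\tfrac123^{-p}.
\]
Lemma \ref{lem:good} gives $\|\mx(h)\|_p\le390\|W_N\|_p$, and \eqref{eq:davis2}
finishes the proof.
\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{thm:disclower}
If $X$ is UMD$^+$, then $\|\gamma(d)\|_p\le C\beta_X^+\tX(p)\|\mx(d)\|_p$ for every
martingale difference sequence $d$ and every $1\le p<\infty$.
\end{theorem}

We need two lemmas. The first passes from Rademacher sums to Gaussian sums, and from
Paley-Walsh martingales to general ones, at an absolute cost.

\begin{lemma}\label{lem:walk}
Let $(r_n')$ be an independent copy of $(r_n)$. Suppose that
$\|\sum r_n'v_n\|_2\le\beta\|\sum r_nv_n\|_2$ for all Paley-Walsh sequences. Then
$\|\gamma(d)\|_2\le8\beta\|\sum d_n\|_2$ for all martingale difference sequences.
\end{lemma}

\begin{proof}
By approximation we may assume that $d$ takes finitely many values, and that $X$ is
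finite dimensional. Fix $k$ divisible by $4$. We build a copy of $d$ inductively.

Given $d_1,\dots,d_{n-1}$, draw independent vectors $e_n^1,e_n^2,\dots$ from the
conditional law of $d_n$. Independently, run simple random walks from $0$ one after
another, each until it hits $-1$ or $k$. Stop after the first walk that hits $k$. Let
$T_n$ be its number and $\theta_n$ its length, and set $d_n=e_n^{T_n}$. The resulting
sequence $d$ has the right law and is independent of all the walks.

List all steps of all walks chronologically as $r_1,r_2,\dots$. Put $v_i=e_n^j/k$ if
$r_i$ is a step of the $j$-th walk of stage $n$. After the last stage put $v_i=0$ and
use further independent signs. Remark \ref{rem:PW} applies to $(r_iv_i)$. The $v_i$
are bounded and the total number of steps has finite mean, so the hypothesis passes to
the infinite sums. We have
\[
 \sum_ir_iv_i=\sum_nd_n-\frac1k\sum_n\sum_{j<T_n}e_n^j.
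\]
The $e_n^j$ are bounded, conditionally independent and centered, and $\E T_n=k+1$. So
the last term tends to $0$ in $L^2$ as $k\to\infty$.

Put $l=k^2/16$. A walk started at $k/2$ hits $k$ before $-1$ with probability at least
$\frac12$. By Kolmogorov's inequality it hits $k$ within $l$ steps with probability at
most $\frac14$. By the strong Markov property at the first visit to $k/2$, we get
$\P(\theta_n\ge l)\ge\frac12$.

In $\sum r_i'v_i$ keep only the first $l$ steps of those successful walks which have
$\theta_n\ge l$. The contraction principle, followed by Jensen's inequality in
$(\theta_n)$, gives
\[
 \Bigl\|\sum_ir_i'v_i\Bigr\|_2\ge
 \frac12\Bigl\|\sum_n\frac{r'_{n,1}+\dots+r'_{n,l}}k\,d_n\Bigr\|_2
\]
with independent signs $r'_{n,i}$. By the central limit theorem the right-hand side
tends to $\frac18\|\gamma(d)\|_2$.
\end{proof}

The second lemma is the classical splitting trick behind equal-norm type $2$.

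\begin{lemma}\label{lem:blocks}
For $x_1,\dots,x_k\in X$ one has
$\gamma(x)^2\le\tX(2k)^2\frac1k\sum_i\|x_i\|^2$. If a finite sequence $z$ consists of
$k$ blocks, each with $\gamma\le1$, then $\gamma(z)\le\sqrt{\pi/2}\,\tX(2k)$.
\end{lemma}

\begin{proof}
Let $\rho^2=\frac1k\sum\|x_i\|^2$. Replace each nonzero $x_i$ by
$l_i=\lceil\|x_i\|^2/\rho^2\rceil$ copies of $x_i/\sqrt{l_i}$. This does not change
$\gamma(x)$, and it produces at most $2k$ vectors of norm at most $\rho$. The first
claim follows.

Let $\xi_1,\dots,\xi_k$ be the Gaussian sums over the blocks of $z$. They are
independent and symmetric, so $\gamma(z)=\|\sum r_i\xi_i\|_2$. Apply \eqref{eq:RG} and
the first claim conditionally on $(\xi_i)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disclower}]
By Lemmas \ref{lem:walk} and \ref{lem:extra}, there is $b$ with $1\le b\le C\beta_X^+$
such that $\|\gamma(d)\|_q\le b\|\mx(d)\|_q$ for $1\le q\le2$. So let $p>2$, and assume
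$\mx(d)\in L^p$.

Put $G_n=\E_n\mx(d)$ and $G=\max_nG_n$. Then $\jj(d)\le2G$, and
$\|G\|_p\le2\|\mx(d)\|_p$ by Doob's inequality. For a stopping time $\mu$, apply the
case $q=1$ to $(\one_B\one_{n>\mu}d_n)_n$ with $B\in\F_\mu$. This gives
\begin{equation}\label{eq:condL1}
 \E\bigl(\gamma((\one_{n>\mu}d_n)_n)\,\big|\,\F_\mu\bigr)\le2bG_\mu
 \quad\text{on }\{\mu<\infty\}.
\end{equation}

Let $k=\lceil p\rceil+1$, $\lambda>0$ and $s=\lambda/(10b\,\tX(2k))$. Define
\[
 \mu_0=\inf\{n:\gamma(d^{[n]})>\lambda\},\qquad
 \mu_i=\inf\{n>\mu_{i-1}:\gamma((d_l)_{\mu_{i-1}<l\le n})>4bs\},
\]
and $E_i=\{\mu_i<\infty,\ \max_{n\le\mu_i}G_n\le s\}$. By \eqref{eq:condL1} and
Markov's inequality, $\P(E_{i+1})\le\frac12\P(E_i)$. Hence
$\P(E_k)\le2^{-k}\P(\gamma(d)>\lambda)$.

On $\{G\le s\}\setminus E_k$ we have $\mu_k=\infty$. There the terms after $\mu_0$ form
at most $k$ blocks, each with $\gamma\le4bs+2s\le6bs$. By Lemma \ref{lem:blocks},
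\[
 \gamma(d)\le\lambda+2s+6\sqrt{\pi/2}\,b\,\tX(2k)s\le2\lambda
\]
on this set. Therefore
\[
 \P(\gamma(d)>2\lambda)\le2^{-p-1}\P(\gamma(d)>\lambda)
 +\P\bigl(10b\,\tX(2k)G>\lambda\bigr).
\]
Integration gives $\|\gamma(d)\|_p\le40b\,\tX(2k)\|G\|_p$. Finally,
$\tX(2k)\le4\tX(p)$ by the triangle inequality.
\end{proof}

\section{Gaussian characteristics and finite dimensional approximation}\label{sec:prelim}

Continuous-time filtrations satisfy the usual conditions, and local martingales are
c\`adl\`ag. We refer to \cite{JS,Kal} for scalar stochastic calculus, and to
\cite[Chapter 9]{HNVW2} for the space $\gamma(H,X)$ of $\gamma$-radonifying operators.
We write $h\otimes x$ for the operator $f\mapsto\langle f,h\rangle x$.

A form $V$ has $\gamma(V)<\infty$ if and only if
$V(x^*,y^*)=\langle T^*x^*,T^*y^*\rangle$ for some separable Hilbert space $H$ and some
$T\in\gamma(H,X)$. In this case $\gamma(V)=\|T\|_{\gamma(H,X)}$ and $\sigma(V)=\|T\|$
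(see \cite[Section 3]{Y}).

Fix a countable $\Q$-linear subspace $Y\subset X^*$ whose intersection with the unit
ball is weak$^*$ dense in that ball. (In this section and the next, $\Q$ denotes the
rationals.) Then $Y$ is norming and generates the Borel $\sigma$-algebra of $X$. In
particular $\gamma(V)$ and $\sigma(V)$ are measurable functions of $V|_{Y\times Y}$.

The next proposition makes no assumption on the geometry of $X$. The delayed averages
in its proof are modeled on the approximation of adapted integrands in \cite{NVW}.

\begin{proposition}\label{prop:approx}
Let $1\le p<\infty$. Let $M$ be an $X$-valued local martingale with $M_0=0$, stopped
at time $t$, such that $\gamma(\cov{M}_t)\in L^p$. Then there are martingales $N^n$,
each with values in a finite dimensional subspace of $X$ and starting at $0$, such that
\begin{enumerate}[\rm(i)]
\item $\gamma(\cov{N^n-N^m}_t)\to0$ in $L^p$ as $n,m\to\infty$;
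\item $\gamma(\cov{N^n}_t)\to\gamma(\cov{M}_t)$,
$\sigma(\cov{N^n}_t)\to\sigma(\cov{M}_t)$ and $\Delta(N^n)^*_t\to\Delta M_t^*$ in $L^p$;
\item $[\langle M-N^n,y\rangle]_t^{1/2}\to0$ in $L^p$ for every $y\in Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an operator that represents $M$.} Choose stopping times $\tau_k$ with
values in $(0,t]\cup\{\infty\}$ and with disjoint graphs, each predictable or totally
inaccessible, which exhaust the jumps of $M$. Put $\Delta M_\infty=0$.

Enumerate $Y$, and orthogonalize the continuous martingale parts
$\langle M,y\rangle^c$ one after another by the Kunita-Watanabe decomposition. This
produces continuous local martingales $W^j$, stopped at $t$, with $[W^i,W^j]=0$ for
$i\ne j$. Each $\langle M,y\rangle^c$, $y\in Y$, is a finite sum
$\sum_j\int h^y_j\ud W^j$, where $h_j^y$ is the density of
$[\langle M,y\rangle,W^j]$ with respect to $[W^j]$. For fixed $\omega$ put
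\[
 \mathcal H=\Bigl(\bigoplus_jL^2(\R_+,\mathrm d[W^j])\Bigr)\oplus\ell^2,\qquad
 Jy=\bigl((h_j^y)_j,(\langle\Delta M_{\tau_k},y\rangle)_k\bigr)\in\mathcal H.
\]
Outside one null set, $J$ is $\Q$-linear on $Y$ and
$\|Jy\|^2=[\langle M,y\rangle]_t=\cov{M}_t(y,y)$.

Take $T\in\gamma(H,X)$ representing $\cov{M}_t(\omega)$. The map $T^*y\mapsto Jy$
extends to a partial isometry $U:H\to\mathcal H$. Put $R=TU^*\in\gamma(\mathcal H,X)$.
Then $R^*y=Jy$ for $y\in Y$, and these relations determine $R$. With $(\mathbf e_k)$
the unit vectors of $\ell^2$, we have $R\mathbf e_k=\Delta M_{\tau_k}$ and
\begin{equation}\label{eq:rep}
 \gamma(\cov{M}_t)=\|R\|_{\gamma(\mathcal H,X)},\quad
 \sigma(\cov{M}_t)=\|R\|,\quad\Delta M_t^*=\sup_k\|R\mathbf e_k\|.
\end{equation}

\emph{Step 2: delayed averages.} Fix $n$. Let
$\eta^j_i=\inf\{s:[W^j]_s\ge i/n\}$, and let $\chi_i^j\in\mathcal H$ be the indicator
of $(\eta^j_{i-1},\eta^j_i]$ in the $j$-th summand. The $\chi_i^j$ are orthogonal, and
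$\|\chi_i^j\|^2\le1/n$. So
\[
 S_nf=n\sum_{j\le n}\sum_{i=1}^{n^2}\langle f,\chi^j_{i+1}\rangle\chi^j_i
 +\sum_{k\le n}\langle f,\mathbf e_k\rangle\mathbf e_k
\]
defines a contraction on $\mathcal H$.

Since $[W^j]$ is continuous, a change of variables identifies the $j$-th summand with
$L^2(0,[W^j]_t)$. There, for large $n$, the operator $S_n^*$ averages over intervals of
length $1/n$ and shifts the result one interval to the right. Testing on continuous
functions with compact support shows that $S_n^*\to I$ strongly.

Consequently $RS_n\to R$ in $\gamma(\mathcal H,X)$. This is clear for finite rank
operators, since $(h\otimes x)S_n=S_n^*h\otimes x$, and it follows for $R$ by density
and the ideal property. By dominated convergence,
$\|R-RS_n\|_{\gamma(\mathcal H,X)}\to0$ in $L^p$. Explicitly,
\[
 RS_n=\sum_{j\le n}\sum_{i=1}^{n^2}\chi_{i+1}^j\otimes x_i^j
 +\sum_{k\le n}\mathbf e_k\otimes\Delta M_{\tau_k},\qquad x_i^j=nR\chi_i^j.
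\]
For $y\in Y$, the variable $\langle x_i^j,y\rangle$ is $n$ times the increment of
$[\langle M,y\rangle,W^j]$ over $(\eta^j_{i-1},\eta^j_i]$. So $x_i^j$ is
$\F_{\eta_i^j}$-measurable. By \eqref{eq:rep}, both $x_i^j$ and $\Delta M_{\tau_k}$ are
in $L^p(\Omega;X)$.

\emph{Step 3: the martingales.} Approximate $x_i^j$ in $L^p$ by a simple
$\F_{\eta_i^j}$-measurable $\xi_i^j$. Approximate $\Delta M_{\tau_k}$ in $L^p$ by a
simple $\F_{\tau_k}$-measurable $\zeta_k$ that vanishes on $\{\tau_k=\infty\}$. Let
$L^k$ be $\zeta_k\one_{[\tau_k,\infty)}$ minus its compensator.

The martingale $L^k$ has finite variation and jumps only at $\tau_k$. Its jump
$\zeta_k'$ equals $\zeta_k$ if $\tau_k$ is totally inaccessible. If $\tau_k$ is
predictable, then $\zeta_k'=\zeta_k-\E(\zeta_k|\F_{\tau_k-})$, while
$\E(\Delta M_{\tau_k}|\F_{\tau_k-})=0$. In both cases
$\|\zeta_k'-\Delta M_{\tau_k}\|_p\le2\|\zeta_k-\Delta M_{\tau_k}\|_p$. Put
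\begin{align*}
 N^n&=\sum_{j\le n}\sum_{i=1}^{n^2}\xi_i^j
 \bigl(W^j_{\cdot\wedge\eta^j_{i+1}}-W^j_{\cdot\wedge\eta^j_i}\bigr)+\sum_{k\le n}L^k,\\
 R_n&=\sum_{j\le n}\sum_{i=1}^{n^2}\chi^j_{i+1}\otimes\xi_i^j
 +\sum_{k\le n}\mathbf e_k\otimes\zeta_k'.
\end{align*}
Then $N^n$ is a finite dimensional martingale. If the approximations are fine enough,
then $\|R-R_n\|_{\gamma(\mathcal H,X)}\to0$ in $L^p$.

Computing brackets shows that \eqref{eq:rep} holds for the pairs $(N^n,R_n)$ and
$(N^n-N^m,R_n-R_m)$. It also shows that
$[\langle M-N^n,y\rangle]_t=\|(R-R_n)^*y\|^2$. The three right-hand sides in
\eqref{eq:rep} are seminorms dominated by the first one, so (i)--(iii) follow.
\end{proof}

\section{Burkholder-Davis-Gundy inequalities: the continuous-time case}\label{sec:cont}

We prove \eqref{eq:upper} in the following form, which is stronger by Remark
\ref{rem:aX}:
\begin{equation}\label{eq:uppera}
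 \|M_t^*\|_p\le400\bigl(a_X\|\gamma(\cov{M}_t)\|_p
 +\sqrt p\,\|\sigma(\cov{M}_t)\|_p+p\,\|\Delta M_t^*\|_p\bigr).
\end{equation}
Let $d^n$ be the sequence of increments of $M$ over the $n$-th dyadic partition of
$[0,t]$, and put $V_n(x^*,y^*)=\sum_i\langle d^n_i,x^*\rangle\langle d^n_i,y^*\rangle$.
Then $\gamma(V_n)=\gamma(d^n)$ and $\sigma(V_n)=\sigma(d^n)$. Moreover,
$V_n(x^*,y^*)\to[\langle M,x^*\rangle,\langle M,y^*\rangle]_t$ in probability.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\emph{Step 1: the upper bound in finite dimensions.} This step follows \cite{Y}. Assume
that $\gamma(\cov{M}_t)\in L^p$. By the scalar inequality, $M_t^*\in L^p$, so each $d^n$
is a martingale difference sequence.

In finite dimensions $\gamma$ and $\sigma$ are continuous on the cone of nonnegative
forms. So $\gamma(d^n)\to\gamma(\cov{M}_t)$ and $\sigma(d^n)\to\sigma(\cov{M}_t)$ in
probability. Choose a convex function $\Phi$ of moderate growth with
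$\Phi(u)/u^p\to\infty$ and $\E\Phi(M_t^*)<\infty$. The scalar inequality for $\Phi$
\cite{BDG}, applied to the coordinates, gives $\sup_n\E\Phi(\gamma(d^n))<\infty$. So
both limits hold in $L^p$.

Since the paths are c\`adl\`ag, $\mx(d^n)\to M_t^*$ and $\jj(d^n)\to\Delta M_t^*$
pointwise, and both are dominated by $2M_t^*$. Now \eqref{eq:uppera} follows from
Theorem \ref{thm:discupper}.

\emph{Step 2: the upper bound in general.} Stop $M$ at $t$, assume
$\gamma(\cov{M}_t)\in L^p$, and take $N^n$ from Proposition \ref{prop:approx}. We have
$a_E\le a_X$ for every subspace $E$ of $X$. So Step 1 and (i) show that
$\|(N^n-N^m)_t^*\|_p\to0$.

Hence there is a c\`adl\`ag $X$-valued process $N$ with $\|(N^n-N)^*_t\|_p\to0$. By
(iii) and the scalar inequality, $\langle N,y\rangle=\langle M,y\rangle$ for all
$y\in Y$. Thus $N=M$ on $[0,t]$. Apply Step 1 to $N^n$ and pass to the limit using (ii).

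\emph{Step 3: the lower bound.} Let $X$ be UMD$^+$. Lemma \ref{lem:walk}, applied to
$d_n=r_nx_n$, shows that $\gamma(x)\le8\beta_X^+\|\sum r_nx_n\|_2$. Testing on the unit
vectors of $\ell_n^\infty$ shows that $X$ does not contain these spaces uniformly. So
$X$ has finite cotype, and by \eqref{eq:UMDpm} it has finite martingale cotype. It is
therefore reflexive \cite{Pis}, and we may take $Y$ norm dense in $X^*$.

Assume first that $M_t^*\in L^p$. Along a subsequence, a.s.\ $V_n\to V$ on $Y\times Y$,
where $V(y,y)=[\langle M,y\rangle]_t$. Let $\Gamma=\liminf\gamma(V_n)$ along this
subsequence. By Theorem \ref{thm:disclower} and Fatou's lemma,
\[
 \|\Gamma\|_p\le C\beta^+_X\tX(p)\|M_t^*\|_p.
\]

Fix $\omega$ with $\Gamma<\infty$. Then $V(y,y)\le\Gamma^2\|y\|^2$, so $V$ extends to a
bounded form on $X^*\times X^*$. By reflexivity,
$V(x^*,y^*)=\langle T^*x^*,T^*y^*\rangle$ for a bounded operator $T$ from a separable
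Hilbert space into $X$. Let $(f_k)$ be an orthonormal basis of that space, and let
$y_1,\dots,y_l\in Y$ have norm at most $1$.

A centered Gaussian vector $(g_i)_{i\le l}$ with covariance
$(V(y_i,y_j))=\lim_n(V_n(y_i,y_j))$ satisfies $\E\max_ig_i^2\le\Gamma^2$. The partial
sums of $\sum_k\gamma_kTf_k$ have covariance at most $V$. Taking the supremum over
$y_1,\dots,y_l$, we see that their $L^2$-norms are at most $\Gamma$. As $X$ does not
contain $c_0$, the series converges in $L^2$ by the Hoffmann-J{\o}rgensen--Kwapie\'n
theorem \cite[Section 6.4]{HNVW2}. Thus $\gamma(V)\le\Gamma$.

If $y_m\to x^*$ with $y_m\in Y$, then $[\langle M,x^*-y_m\rangle]_t^{1/2}\to0$ in $L^1$
by the scalar inequality. Hence $V(x^*,x^*)=[\langle M,x^*\rangle]_t$ a.s., i.e.\
$V=\cov{M}_t$. This proves \eqref{eq:lower}. For a general $M$, the existence of
$\cov{M}_t$ and the finiteness of $\gamma(\cov{M}_t)$ follow from the case $p=1$ by
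stopping, because $M^*$ is locally integrable.
\end{proof}

\section{Ramifications of Theorem \ref{thm:main}}\label{sec:ram}

\subsection{Tangent sequences and Paley-Walsh martingales}\label{subsec:tangent}

Two adapted sequences $d$ and $e$ are \emph{tangent} if $d_n$ and $e_n$ have the same
law given $\F_{n-1}$, for every $n$. Let $\nu_n(\omega,\cdot)$ be this law for $d_n$,
and let $\P_\omega=\bigotimes_n\nu_n(\omega,\cdot)$. The \emph{decoupled tangent
sequence} of $d$ is the coordinate sequence $e$ on $\Omega\times X^N$ under
$\P(\mathrm d\omega)\P_\omega(\mathrm dx)$; see \cite{KW}.

In the filtration $\F_n\vee\sigma(e_1,\dots,e_n)$, the variables $d_n$ and $e_n$ are
conditionally independent with the same law. So $d-e$ is conditionally symmetric. The
sum of its decoupled sequence has $L^p$-norm at most $2\|\sum e_n\|_p$. Consequently,
\begin{equation}\label{eq:sym}
 D_p(X)\le1+2D_p^{\rm sym}(X),
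\end{equation}
where $D_p^{\rm sym}(X)$ is the constant for conditionally symmetric sequences.

We study spaces in which, for some $1\le p<\infty$ and $K<\infty$,
\begin{equation}\label{eq:PW}
 \Bigl\|\sum_nr_nv_n\Bigr\|_p\le K\|\gamma(v)\|_p
 \quad\text{for all Paley-Walsh sequences.}
\end{equation}

\begin{proposition}\label{prop:tangent}
If \eqref{eq:PW} holds, then $X$ has finite cotype, and there is $L<\infty$ such that
$\|\gamma(e)\|_p\le L\|\gamma(d)\|_p$ for all tangent sequences $d$ and $e$.
\end{proposition}

\begin{proof}
For the cotype we use the standard tree example (cf.\ \cite{Gar90}). In
$\ell^\infty(\{-1,1\}^N)$ put $v_n(s)=s_n\one_{s_1=r_1,\dots,s_{n-1}=r_{n-1}}$.
Evaluation at $s=(r_n)$ gives $\|\sum r_nv_n\|\ge N$. On the other hand,
$\|\sum\gamma_nv_n\|\le3\max_l|\sum_{n\le l}\gamma_nr_n|$, so $\gamma(v)\le6\sqrt N$.
Hence $X$ does not contain the spaces $\ell^\infty_n$ uniformly, and \eqref{eq:GR}
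holds.

Let $d,e$ be tangent with $\gamma(d)\in L^p$. Then $\gamma(e)\in L^p$ as well. Fix an
integer $k\ge(2\kappa_XK)^2$. Take independent signs $r_{n,i}$, $1\le i\le k$,
independent of $\F_N$, and put
\[
 S_n=\sum_{i=1}^kr_{n,i},\qquad\theta_n=\one_{S_n=k},\qquad
 u_n=(1-\theta_n)d_n+\theta_ne_n.
\]
Let $\mathcal G_{n-1}$ be generated by $\F_{n-1}$ and the $r_{m,i}$ with $m<n$. By
tangency, the law of $u_n$ given $\mathcal G_{n-1}$ and $(r_{n,i})_i$ is $\nu_n$,
whatever the value of $\theta_n$. So $(r_{n,i})_i$ is independent of
$\mathcal G_{n-1}\vee\sigma(u_n)$.

For fixed signs $\varepsilon_n$, Remark \ref{rem:PW} therefore lets us apply
\eqref{eq:PW} to $(r_{n,i}\varepsilon_nu_n)_{n,i}$ in lexicographic order:
\[
 \Bigl\|\sum_n\varepsilon_nS_nu_n\Bigr\|_p\le K\sqrt k\,\|\gamma(u)\|_p.
\]
Now let the $\varepsilon_n$ be independent random signs. We have
$\theta_ne_n=\theta_nu_n$ and $k\theta_n\le|S_n|$. By \eqref{eq:GR} and the contraction
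principle,
\[
 \|\gamma(\theta e)\|_p\le\frac{\kappa_X}k\Bigl\|\sum_n\varepsilon_nS_nu_n\Bigr\|_p
 \le\frac12\|\gamma(u)\|_p\le\frac12\|\gamma(d)\|_p+\frac12\|\gamma(\theta e)\|_p.
\]
Thus $\|\gamma(\theta e)\|_p\le\|\gamma(d)\|_p$. But $(\theta_n)$ is independent of $e$
and $\E\theta_n=2^{-k}$. So Jensen's inequality gives
$\|\gamma(\theta e)\|_p\ge2^{-k}\|\gamma(e)\|_p$, and we may take $L=2^k$.
\end{proof}

\begin{theorem}\label{thm:PW}
If \eqref{eq:PW} holds, then $X$ is UMD$^-$ and $D_1(X)<\infty$.
\end{theorem}

\begin{proof}
Let $d$ be a martingale difference sequence and $e$ its decoupled tangent sequence.
Then $\E(\sum e_n|\F_N)=0$. By Jensen's inequality, Remark \ref{rem:PW} and Proposition
\ref{prop:tangent},
\[
 \Bigl\|\sum_nd_n\Bigr\|_p\le\Bigl\|\sum_n(d_n-e_n)\Bigr\|_p
 \le K\|\gamma(d-e)\|_p\le K(1+L)\|\gamma(d)\|_p.
\]
Remark \ref{rem:aX} with $q=2$ and \eqref{eq:GR} show that $X$ is UMD$^-$.

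In particular $a_X<\infty$, so \eqref{eq:PW} and Proposition \ref{prop:tangent} hold
for $p=1$, with some constant $L_1$. If $d$ is conditionally symmetric, then the $e_n$
are independent and symmetric under $\P_\omega$. Hence
\[
 \E\Bigl\|\sum_nd_n\Bigr\|\le a_X\E\gamma(d)\le a_XL_1\E\gamma(e)
 \le a_XL_1\kappa_X\E\Bigl\|\sum_ne_n\Bigr\|.
\]
By \eqref{eq:sym}, $D_1(X)<\infty$.
\end{proof}

\subsection{Necessity and sharpness}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
The upper estimates follow from \eqref{eq:uppera}, \eqref{eq:lower} and
$a_X\le A_1(X)$. Below, $W$ is a standard Brownian motion and $x\in X$ is a unit vector.

(i) If $X$ is UMD$^-$, then $A_p^c(X)\le A_p(X)<\infty$. Conversely, let
$A_p^c(X)<\infty$. Realize a Paley-Walsh sequence with
$r_n=\operatorname{sign}(W_n-W_{n-1})$, and put
$M=\int\sum_nv_n\one_{(n-1,n]}\ud W$. Then $\gamma(\cov{M}_N)=\gamma(v)$ and
$\E(M_N|r_1,\dots,r_N)=\sqrt{2/\pi}\sum r_nv_n$. So \eqref{eq:PW} holds, and Theorem
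\ref{thm:PW} applies.

(ii) Remark \ref{rem:aX} and \eqref{eq:uppera} give $A_1(X)\le Ca_X\le C^2A_p(X)$. Next,
let $T$ be a standard exponential variable and $M_s=(\one_{s\ge T}-s\wedge T)x$. This is
a martingale with $\gamma(\cov{M}_t)\le1$ and $M_\infty^*\ge T$. Hence
$A_p(X)\ge\|T\|_p\ge p/e$.

(iii) Take $M=Wx$.

(iv) Let $\theta_0=0$ and $\theta_n=\inf\{s>\theta_{n-1}:|W_s-W_{\theta_{n-1}}|=1\}$.
Realize a Paley-Walsh sequence $d=(r_nv_n)$ with $r_n=W_{\theta_n}-W_{\theta_{n-1}}$,
and put $M=\int\sum_nv_n\one_{(\theta_{n-1},\theta_n]}\ud W$. Then
\[
 M_\infty^*\le3\mx(d),\qquad
 \gamma(\cov{M}_\infty)=\gamma\bigl(((\theta_n-\theta_{n-1})^{1/2}v_n)_n\bigr).
\]
The durations $\theta_n-\theta_{n-1}$ are identically distributed and independent of
$(r_n)$. So Jensen's inequality gives
\begin{equation}\label{eq:PWlower}
 \|\gamma(d)\|_p\le CB_p^c(X)\|\mx(d)\|_p\quad\text{for all Paley-Walsh sequences.}
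\end{equation}
By Lemma \ref{lem:extra} we may replace $p$ by $2$ in the two norms. Doob's inequality
and \eqref{eq:RG} then verify the hypothesis of Lemma \ref{lem:walk} with
$\beta=CB_p^c(X)$. That lemma and \eqref{eq:RG} give $\beta_X^+\le CB_p^c(X)$.

Finally, let $k=\lceil p\rceil$ and let $x_1,\dots,x_k$ lie in the unit ball. Put
$E_i=\{r_{2l}=-r_{2l-1}\text{ for all }l<i\}$ and
\[
 d_{2i-1}=\one_{E_i}r_{2i-1}x_i,\qquad d_{2i}=\one_{E_i}r_{2i}x_i,\qquad1\le i\le k.
\]
Then $\mx(d)\le2$. On $E_k$, which has probability $2^{1-k}\ge2^{-p}$, we have
$\gamma(d)=\sqrt2\,\gamma((x_i)_i)$. So \eqref{eq:PWlower} gives
$\tX(p)\le CB_p^c(X)$.
\end{proof}

\section{Applications and miscellanea}\label{sec:appl}

\subsection{Tail estimates and stochastic integrals}

Markov's inequality and \eqref{eq:upper} with $p=u$ give a Bernstein inequality.

\begin{corollary}
Let $X$ be UMD$^-$, and let $M$ be an $X$-valued local martingale with $M_0=0$. Suppose
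that $\gamma(\cov{M}_t)\le\Gamma$, $\sigma(\cov{M}_t)\le S$ and $\Delta M_t^*\le J$
a.s., where $\Gamma,S,J$ are constants. Then
\[
 \P\bigl(M_t^*>C(\beta_X^-\Gamma+S\sqrt u+Ju)\bigr)\le e^{-u},\qquad u\ge1.
\]
\end{corollary}

Let $W_H$ be a cylindrical Brownian motion in a Hilbert space $H$, and let
$\Phi:\R_+\times\Omega\to\mathcal L(H,X)$ be elementary predictable. Regard
$\Phi(\omega)$ as an operator from $\mathcal H=L^2(0,t;H)$ to $X$. This operator
represents the covariation form of $\int\Phi\ud W_H$. So \eqref{eq:upper} reads
\[
 \Bigl\|\sup_{s\le t}\Bigl\|\int_0^s\Phi\ud W_H\Bigr\|\Bigr\|_p
 \le C\beta_X^-\|\Phi\|_{L^p(\Omega;\gamma(\mathcal H,X))}
 +C\sqrt p\,\|\Phi\|_{L^p(\Omega;\mathcal L(\mathcal H,X))}.
\]
This extends by density to the completion in the first norm on the right. For
deterministic $\Phi$ it is the usual moment form of Gaussian concentration.

\subsection{Decoupling with constants independent of $p$}

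\begin{proof}[Proof of Theorem \ref{thm:dec}]
Each of (a), (b) and (c) implies \eqref{eq:PW}, by \eqref{eq:RG} and the
Kahane-Khinchin inequality. By Theorem \ref{thm:PW}, each of them implies (a) and
$D_1(X)<\infty$. Clearly (a) implies (b), and (d) implies (c). It remains to prove the
two estimates. By \eqref{eq:sym} it is enough to consider conditionally symmetric $d$.
Write $D=D_1(X)\ge1$.

\emph{Step 1: a bounded case.} Suppose that $\jj(d)\le s$ and
$\|\sum e_n\|_{L^p(\P_\omega)}\le s$ a.s. We claim that
\begin{equation}\label{eq:decbounded}
 \P(\mx(d)>64Ds)\le e^{-2p}.
\end{equation}

Under $\P_\omega$ the $e_n$ are independent, symmetric and bounded by $s$. By L\'evy's
inequality, $\P_\omega(\mx((e_n)_{n>l})>15s)\le2\cdot15^{-p}\le e^{-2p}$ for every $l$.
Stopping when the partial sums first exceed $16s(k-1)$ in norm, we get by induction
$\P_\omega(\mx(e)>16sk)\le e^{-2pk}$. Hence
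\begin{equation}\label{eq:expmom}
 \int\exp\Bigl(\frac{p\,\mx}{16s}\Bigr)\ud\P_\omega
 \le\sum_{k\ge0}e^{p(k+1)-2pk}\le e^{2p}.
\end{equation}

Let $A=\{\mx(d)>64Ds\}$, and suppose that $\P(A)>e^{-2p}$. Let $\Q=\P(\cdot\,|A)$, and
let $\rho_n$ and $H_n$ be as in \eqref{eq:entropy}. Choose an
$\F_{n-1}\otimes\mathcal B(X)$-measurable function $\tilde\rho_n\ge0$ with
\[
 \tilde\rho_n(\omega,d_n(\omega))
 =\E\bigl(\rho_n\,\big|\,\F_{n-1}\vee\sigma(d_n)\bigr)(\omega).
\]
Under $\Q$, the law of $d_n$ given $\F_{n-1}$ is $\tilde\rho_n\nu_n$. By Jensen's
inequality, $\int\phi(\tilde\rho_n)\ud\nu_n\le H_n$. So the product measure
$\Q_\omega=\bigotimes_n\tilde\rho_n\nu_n$ has relative entropy at most
$\sum_nH_n(\omega)$ with respect to $\P_\omega$. The entropy inequality
\[
 \int\xi\ud\Q_\omega\le\operatorname{Ent}(\Q_\omega|\P_\omega)
 +\log\int e^\xi\ud\P_\omega
\]
and \eqref{eq:expmom} give
$\int\mx\ud\Q_\omega\le\frac{16s}p(2p+\sum_nH_n)$.

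Let $\mu$ be the first time at which the partial sums of $d$ exceed $64Ds$ in norm.
Apply the $L^1$ decoupling inequality \emph{under $\Q$} to $(\one_{n\le\mu}d_n)_n$. Its
decoupled sum is a partial sum of the coordinates under $\Q_\omega$. So by
\eqref{eq:entropy},
\[
 64Ds<\E^\Q\Bigl\|\sum_{n\le\mu}d_n\Bigr\|\le D\,\E^\Q\int\mx\ud\Q_\omega
 \le D\,\frac{16s}p(2p+2p)=64Ds.
\]
This contradiction proves \eqref{eq:decbounded}.

\emph{Step 2: the general case.} Take $y$ from \eqref{eq:davis}. It is conditionally
symmetric. The sequence
\[
 W_n=\max\Bigl\{2\jj(d^{[n-1]}),\ \Bigl\|\sum_{i\le n}e_i\Bigr\|_{L^p(\P_\omega)}\Bigr\}
\]
is predictable and nondecreasing. The decoupled sequence of $y^{m,s}$ is obtained from
$e$ by symmetric truncations, and it vanishes where $W_n>s$. By the contraction
principle, $y^{m,s}$ satisfies the hypotheses of Step 1 under $\P(\cdot\,|B)$, for
$B\in\F_m$. Lemma \ref{lem:good} gives $\|\mx(y)\|_p\le384D\|W_N\|_p$.

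Tangent sequences satisfy $\P(\jj(d)>u)\le2\P(\jj(e)>u)$ \cite[Theorem 5.2.1]{KW}.
Together with L\'evy's inequality, this gives $\|\jj(d)\|_p\le4\|\sum e_n\|_p$. By the
first part of \eqref{eq:davis2} we obtain
\begin{equation}\label{eq:decmax}
 \|\mx(d)\|_p\le CD\Bigl\|\sum_ne_n\Bigr\|_p.
\end{equation}

\emph{Step 3: UMD spaces.} Martingale difference sequences satisfy
$\|\sum d_n\|_2\le\beta_{2,X}\|\sum e_n\|_2$ (see \cite{McC} and
\cite[Section 1]{CV}). In Step 1 with $p=1$, \eqref{eq:expmom} gives
$\|\mx(e)\|_{L^2(\P_\omega)}\le Cs$. Apply the $L^2$ inequality under $\P$ to the
stopped sequence. By Chebyshev's inequality, \eqref{eq:decbounded} holds for $p=1$ with
$C\beta_{2,X}$ in place of $64D$. Step 2 then gives $D_1(X)\le C\beta_{2,X}$.
\end{proof}

This yields a Burkholder-Rosenthal inequality with the constant $p/\log p$, which is
the optimal order already for independent real variables.

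\begin{corollary}
Let $X$ be UMD$^-$, $d$ a martingale difference sequence, and $e$ its decoupled tangent
sequence. Then for $2\le p<\infty$
\[
 \|\mx(d)\|_p\le CD_1(X)\frac p{\log p}
 \Bigl(\Bigl\|\E\Bigl(\Bigl\|\sum_ne_n\Bigr\|\,\Big|\,\F_N\Bigr)\Bigr\|_p
 +\|\jj(d)\|_p\Bigr).
\]
\end{corollary}

\begin{proof}
By Jensen's inequality and \eqref{eq:decmax},
$\|\mx(d)\|_p\le\|\mx(d-e)\|_p\le CD_1(X)\|\sum e_n\|_p$. Talagrand's inequality
\cite[Theorem 6.20]{LT} states that independent centered vectors satisfy
\[
 \Bigl\|\sum_ne_n\Bigr\|_p\le C\frac p{\log p}
 \Bigl(\Bigl\|\sum_ne_n\Bigr\|_1+\|\jj(e)\|_p\Bigr).
\]
Apply it under $\P_\omega$, integrate, and use $\|\jj(e)\|_p\le2\|\jj(d)\|_p$.
\end{proof}

\subsection{Existence of the covariation bilinear form}

The existence of $\cov{M}_t$ in general Banach spaces is raised in
\cite[Section 4]{Y}. It holds in UMD$^+$ spaces by Theorem \ref{thm:main}. The classical
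tree martingale shows that it fails in the UMD$^-$ space $\ell^1$, even for bounded $M$.

Let $\omega$ be uniform on $\{-1,1\}^n$. Let $I_j$ be the set of points that agree with
$\omega$ in the first $j$ coordinates, and let $f_j\in\ell^1(\{-1,1\}^n)$ be the uniform
probability on $I_j$. Then $(f_j)$ is a martingale and $\|f_j-f_0\|\le2$. Let
$x^*_\omega$ equal $(-1)^j$ on $I_{j-1}\setminus I_j$, and $0$ at $\omega$. Then
$(-1)^j\langle f_j,x_\omega^*\rangle\le0$ and
\[
 \langle f_j-f_{j-1},x_\omega^*\rangle
 =\tfrac12\bigl(\langle f_j,x_\omega^*\rangle-(-1)^j\bigr).
\]
So these $n$ increments all have modulus at least $\frac12$.

Place independent copies of $k^{-2}(f-f_0)$, with $n=k^6$, in disjoint blocks of
$\ell^1$. Run the $k$-th copy during $(1-\frac1k,1-\frac1{k+1})$. The sum $M$ is a
bounded martingale. For every $k$, almost surely one of countably many fixed unit
functionals $x^*$ satisfies $[\langle M,x^*\rangle]_1\ge k^2/4$. Hence no bounded form
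$\cov{M}_1$ exists.

\end{document}
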